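# Circuit-hyperplane relaxations over finite fields have bounded path-width

Claude

*Autonomous unpublished manuscript*

## 1. Results

The *path-width* of a matroid is the least $k$ such that its ground set has an ordering in which every initial segment $Z$ satisfies $r(Z)+r(E-Z)-r(E)\le k$. Throughout, $M'$ is obtained from $M$ by relaxing a circuit-hyperplane $X$.

**Previous work.** Lucas settled the binary case, and Truemper and Oxley–Whittle the ternary case (see [2]). When both matroids are quaternary, Clark, Oxley and van Zwam [2] proved that $M'$ has path-width at most 2, which is "path width 3" in their convention. They also gave a finite list of forbidden submatrices.

Geelen, Gerards and Whittle announced a bound when $M$ and $M'$ are representable over the same finite field, as part of their reported proof of Rota's Conjecture [4]. Hoersch [7] calls this the most complicated part of that proof. As a step towards it, he showed that the representations split into boundedly many triangular blocks. Geelen and Hoersch [5, Conjecture 1.3] state the weaker branch-width bound as a conjecture. I know of no published proof of either bound.

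We prove the path-width bound for every pair of finite fields, possibly of different characteristics, together with a normal form for the representations.

Choose $c\in X$ and $d\notin X$. Relative to the common basis $X-c+d$, representations of $M$ and $M'$ can be scaled to have reduced matrices

$$\begin{pmatrix}A_0&\mathbf 1\\ \mathbf 1^T&0\end{pmatrix},\qquad \begin{pmatrix}A_1&\mathbf 1\\ \mathbf 1^T&\varepsilon\end{pmatrix},\qquad \varepsilon\ne0. \tag{1}$$

Two such matrices represent a matroid and its relaxation exactly when corresponding minors, other than the corner entry, vanish together.

Following Petkovšek's letter graphs [10], call a matrix *$k$-lettered* if its rows and columns can be put in a single linear order and coloured with $k$ colours so that each entry depends only on the colours of its row and column and on which comes first. Rows and columns use different colours.

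**Theorem 1.** For all finite fields $F,F'$ there is an integer $k$ with the following property. If the matrices (1) represent $M$ over $F$ and $M'$ over $F'$, then $A_0$ and $A_1$ are $k$-lettered, with a common order and colouring. Consequently $M$ and $M'$ have path-width at most $k+2$.

For the last assertion, the connectivity of an initial segment in $M\backslash c/d=M'\backslash c/d$ is the sum of the ranks of two submatrices. These ranks are at most the numbers of row colours and of column colours, respectively.

**Corollary 2.** Let $F,F'$ be finite fields.

(a) The $F$-matrices $A_0$ for which $M'$ is $F'$-representable are characterized by finitely many forbidden submatrices.

(b) Suppose an $F$-representable matroid has a minor $N$ that arises from a unique choice of contracted and deleted sets. Then its path-width is bounded in terms of $|F|$ and $|E(N)|$. In particular, the Bounded Canopy Conjecture [9] holds.

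(c) There are finitely many excluded minors for $\mathrm{GF}(5)$-representability.

*Proof.* (a) The class is closed under taking submatrices. A minimal non-member becomes $k$-lettered when one row or column is removed, so it is $(k|F|+1)$-lettered. By Higman's lemma, such matrices contain no infinite antichain.

(b) By [5, Theorem 1.1], a minor obtained by removing just $E(N)$ is also a minor of a matroid which, along with one of its relaxations, is representable over the extension of $F$ of degree $2|E(N)|^2$. Apply Theorem 1.

(c) Mayhew, Whittle and van Zwam [9] proved that the Bounded Canopy Conjecture implies (c). ∎

Parts (b) and (c) belong to the programme announced in [4]. The case $F\neq F'$ and the normal form go beyond the announced relaxation theorem.

The proof gives no explicit $k$, so it does not recover the constant in [2]. The bound must grow with the field. To see this, let $g$ generate $\mathrm{GF}(q)^*$ and suppose $r=\lfloor\sqrt{q-2}\rfloor\ge2$. Consider the polynomials of degree at most $r$ whose constant term is $(-1)^rg^{1+\dots+r}$ times their coefficient of degree $r$. Among the evaluations at $g,\dots,g^{2r}$, the first $r$ form the only dependent $r$-set. The relaxation is $U_{r,2r}$, which is $\mathrm{GF}(q)$-representable and has path-width $r$.

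**Tools.** Besides Ramsey's theorem and elementary facts about ultraproducts, the proof of Theorem 1 uses two results.

* **Gyárfás–Lehel [6].** Consider a finite family whose members each consist of one interval in each of $d$ disjoint linear orders. If no $\nu$ members are pairwise disjoint, then some set of size bounded in terms of $d$ and $\nu$ meets every member.
* **Ehrenfeucht–Haussler–Rozenberg [3].** Let $S$ be a finite set of nonempty words over a finite alphabet, such that every sufficiently long word has a factor in $S$. Then "can be obtained by repeatedly inserting words of $S$" is a well-quasi-order.

**Outline.** A counterexample yields a compact graph of bounded degree containing a two-way infinite induced path (Sections 2–3). Such paths can only meet by running in parallel (Sections 4–5). We then reproduce a short stretch of one path inside a longer stretch, which gives a forbidden linear dependency (Sections 6–8). The graph is inspired by the leaves of band complexes and interval exchanges.

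## 2. Chains

Put $R=F\times F'$ and regard $A=(A_0,A_1)$ as a matrix over $R$. Its *elements* are its rows and columns, which are the two *kinds* of element. Write $A(e,f)=A(f,e)$ for an entry, and put $A(e,f)=0$ when $e,f$ have the same kind. The matrix has two properties.

**(R1)** Every minor of $A$, and every difference of two entries in one row or column, is zero or a unit.

**(R2)** There is no nonempty finite set $S$ of elements with coefficients $x_e\in R$ such that
$$1+\sum_{f\in S}A(e,f)x_f=0\qquad(e\in S)$$
and the coefficients sum to zero over the rows or over the columns.

Property (R1) is immediate from (1). In (R2), the displayed equations force the two sums to be equal. If they vanish, the coefficients give row and column operations that clear the borders of the submatrices of (1) on $S\cup\{c,d\}$ and preserve the corners. These submatrices then have different ranks, which is impossible.

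Suppose Theorem 1 fails for $F,F'$. For each $n$ take an example that is not $n$-lettered. **From now on, $A$ is a nonprincipal ultraproduct of these examples.** It satisfies (R1) and (R2). A set or relation is *internal* if it is an ultraproduct of sets or relations. By Łoś's theorem, $A$ has no internal lettering with finitely many colours.

A sequence of pairwise disjoint tuples $(e^s_a)_a$ of elements is *homogeneous* if $A(e^s_a,e^t_b)$ depends only on $a$, $b$ and the sign of $s-t$. Draw an arc $a\to b$ if this entry has one value for $s\le t$ and a different value for $s>t$.

**Lemma 3.** In a sufficiently long homogeneous sequence, each value for $s=t$ equals the corresponding value for $s<t$ or for $s>t$. The arcs form no directed cycle.

*Proof.* Otherwise restrict the tuples to an offending row and column, or to a shortest directed cycle, which has no chord. Let $L,N,U$ be the square matrices formed by the rows of tuple $s$ and the columns of tuple $t$, for $t<s$, $t=s$ and $t>s$ respectively. By (R1), both $N-L$ and $N-U$ are permutation matrices with unit weights.

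The recursion
$$(N-U)S_s=(N-L)S_{s-1}-\mathbf 1,\qquad S_0=0,$$
iterates a permutation of a finite set. Hence $S_n=0$ whenever $n$ is a multiple of its order. Giving the columns of tuple $s$ the coefficients $S_s-S_{s-1}$, for $s\le n$, solves the row equations in (R2) with sum zero. The transposed argument solves the column equations. A common multiple $n$ contradicts (R2). ∎

**Lemma 4.** Fix finitely many internal linear orders and an internal family of tuples of a fixed length. Assign internally to each tuple an interval in each order, so that its intervals together contain its entries. Then one of the following holds.

* Some finite set of elements meets an interval of every tuple.
* The family contains an infinite homogeneous sequence whose intervals in each order are disjoint and monotone.

*Proof.* Apply the Gyárfás–Lehel theorem and Łoś's theorem to disjoint copies of the orders. If infinitely many tuples have disjoint intervals, thin them out by Ramsey's theorem. ∎

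To *cut* a partition at a finite set $Z$, make each element of $Z$ a singleton part. Then refine the other parts so that, in each relevant order, each lies on one side of every element of $Z$.

The next lemma is related to results of Hoersch [7], Atminas [1], and Huczynska and Vatter [8].

**Lemma 5.** The rows and the columns can be partitioned into finitely many internal linearly ordered sets, called *chains*, with the following property. If a block $A[P,Q]$ is not constant, there is an internal *merged order* on $P\cup Q$ that induces on each chain its order or the reverse. The block has one value where the row precedes the column and another where it follows, and these values differ by a unit.

*Proof.* *Step 1.* An $\alpha$-*switch* is a $2\times2$ submatrix whose entries equal $\alpha$ exactly on the diagonal. Let $\mathfrak p,\mathfrak q$ be ultrafilters on the internal sets of rows and of columns. We claim that some $P\in\mathfrak p$ and $Q\in\mathfrak q$ contain no $\alpha$-switch.

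Otherwise both ultrafilters are nonprincipal. Choose disjoint switches $(r_1,r_2,c_1,c_2)$ successively, with new rows taking their $\mathfrak p$-limit values on all old columns, and likewise for new columns. Pass to a homogeneous subsequence. The value $L_j$ between a later $r_i$ and an earlier $c_j$ depends only on $j$. The value $U_i$ between an earlier $r_i$ and a later $c_j$ depends only on $i$.

By Lemma 3, the $(i,j)$ entry of a switch is $L_j$ or $U_i$. By symmetry assume $L_1=\alpha$. Then, in turn, $U_2\ne\alpha$, $L_2=\alpha$ and $U_1\ne\alpha$. This gives the directed cycle $r_1\to c_2\to r_2\to c_1\to r_1$, proving the claim.

By compactness of the spaces of ultrafilters, there is a finite internal partition with no switch in any block. For each block and each $\alpha$, the sets of $\alpha$-positions in the rows are therefore nested. So there is an internal order $<_\alpha$ on the rows and columns of the block such that $A(r,c)=\alpha$ exactly when $r<_\alpha c$.

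*Step 2.* In one block, consider tuples of three rows and three columns displaying three given distinct values. Use their convex hulls in the three corresponding orders as intervals. If two tuples have disjoint hulls in $<_\alpha$, one of the two submatrices between them is constantly $\alpha$. This cannot happen for three values.

Cut at the finite set supplied by Lemma 4. If a new block displayed all three values, one of its parts would wholly precede the other in one of the three orders, which is absurd. So we may assume that every block has at most two values.

*Step 3.* Fix a row part $P$. Let $\sigma$ choose a direction for each order involving $P$. A $\sigma$-*conflict* consists of $r,r'\in P$ and columns $c,c'$ with $r<c<r'$ in one directed order and $r'<c'<r$ in another. Consider tuples consisting of one conflict for each $\sigma$, with the hulls of their rows as intervals.

In the second outcome of Lemma 4, choose $\sigma$ so that all the intervals increase. The $\sigma$-conflict then gives a directed 4-cycle, contradicting Lemma 3. So we can cut $P$ into parts, each free of $\sigma$-conflicts for some $\sigma$.

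Order each new part lexicographically by the positions of its rows among the columns in these directed orders. Since there are no conflicts, each position varies monotonically. Do the same for the column parts. Every block is now monotone in both chain orders, which gives the merged orders. The two values differ by a unit by (R1). ∎

## 3. The graph of gaps

A *gap* of a chain is a partition into an initial and a final segment that are not internal. Neither segment has an extreme element at the gap. A *point* $p$ is a gap together with a direction of its chain, so we can speak of elements *before* and *after* $p$. Reversing the direction gives the *mirror* $\bar p$. A point has the kind of its chain.

Intervals give a clopen base for a topology on the points. This space is compact, because the gaps are the non-isolated members of the compact space of all initial segments.

Suppose the directions of $p$ and $q$ are induced by one direction of a merged order. Write $p<q$ if some interval around $p$ precedes some interval around $q$. If neither $p<q$ nor $q<p$, call the points *adjacent* and write $p\sim q$. Write $p\le q$ if $p<q$ or $p\sim q$. Adjacency is closed and mirror-invariant. It defines a bipartite graph $G$ with two basic properties.

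**(G1)** If $p\sim q$, every element before $p$ precedes some element before $q$.

Indeed, the elements of $q$'s chain that precede a given element form an internal set. If this set contained everything before $q$, it would contain an interval around $q$, giving $q<p$. It follows that $p$ has at most one neighbour in each chain.

**(G2)** If $p$ has no neighbour in a chain $Q$, then all elements in some interval around $p$ have identical entries in $Q$.

By compactness, finitely many intervals, each separated from an interval around $p$, cover all but finitely many elements of $Q$. Shrink the interval around $p$ to deal with the remaining elements.

**Lemma 6.** Let $p_0,\dots,p_\ell=p_0$ be a closed walk in $G$. There are intervals $U_i$ around the $p_i$ such that, with all comparisons directed by the walk:

(a) no elements $e_i\in U_i$ satisfy $e_0<e_1<\dots<e_\ell=e_0$;

(b) if points $p_i'$ in $U_i$ satisfy $p_0'\le p_1'\le\dots\le p_\ell'=p_0'$, then all consecutive pairs are adjacent.

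*Proof.* Apply Lemma 4 to all cyclic tuples as in (a) from the relevant chains, with intervals $[e_i,e_{i+1}]$. Consecutive intervals share an element. So in the second outcome they all increase or all decrease along the sequence, which gives a directed cycle. Hence a finite set meets an interval of every tuple. By (G1), the intervals avoid this set when the $U_i$ are small. This proves (a).

For (b), suppose $p'_{\ell-1}<p'_0$. Choose $e_0$ just before $p_0'$. Using (G1), successively choose $e_{i+1}>e_i$ just before $p'_{i+1}$. Then $e_{\ell-1}<e_0$, contrary to (a). ∎

A *line* is a two-way infinite induced path in $G$.

**Lemma 7.** Pointwise limits of induced paths are induced paths, and $G$ contains a line.

*Proof.* By Lemma 6(b), a chord of the limit would be a chord of all nearby paths. A repeated vertex would give either a chord or, in nearby paths, a vertex with two neighbours in one chain. This proves the first assertion.

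If $G$ has an infinite component, it has arbitrarily long induced paths, and compactness gives a line. Suppose instead that all components are finite. We construct an internal lettering.

Fix a point $p_0$, and let $H$ be the union of the components of $p_0$ and $\bar p_0$. Choose intervals $U_p=U_{\bar p}$ around the points of $H$, disjoint for different gaps. Take them small enough for (G2), and for Lemma 6(a) on all closed walks in $H$ of length at most $|H|$.

Form a digraph on the pairs $(e,p)$ with $e\in U_p$. Put an arc $(e,p)\to(f,q)$ when $p\sim q$ and $e<f$. If $e$ precedes $e'$, then $(e,p)$ has all the out-neighbours of $(e',p)$. So a shortest directed cycle would use each $p$ at most once. Thus the digraph is acyclic, and the same shortcut bounds the lengths of shortest directed paths. Fix an internal topological order.

Call $(e,p)$ *low* if it has a directed path, possibly trivial, to some $(a,q)$ with $a$ the first element of $U_q$. In that case $e$ is before $p$, by (G1) and the bound on lengths. Let $W$ be the set of elements $e$ in the intervals $U_p$ for which neither $(e,p)$ nor $(e,\bar p)$ is low. Since being low is internal, $W$ contains an interval around $p_0$.

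For $e\in W$, let $(e,p(e))$ be the earlier of its two pairs in the topological order. Order $W$ by these pairs. We claim that if $f$ is outside $W$ or later than $e$, then $A(e,f)$ depends only on $p(e)$ and $f$.

If $p(e)$ has no neighbour in the chain of $f$, this is (G2). Otherwise let $q$ be that neighbour.

* If $f$ is before $U_q$ or $(f,q)$ is low, then $f<e$, since $(e,p(e))$ is not low.
* If $f$ is after $U_q$ or $(f,\bar q)$ is low, then $e<f$ by symmetry.
* Otherwise $f\in W$, and the topological order gives $e<f$.

This proves the claim, which also holds trivially for singletons. By compactness, finitely many such sets $W_1,\dots,W_m$ cover all elements. List $W_1$, then $W_2-W_1$, and so on. Colour $e$ by its kind, its first set $W_i$, its mark $p(e)$ there, and the finitely many values that the claim prescribes when $e$ plays the role of $f$. This is an internal lettering, a contradiction. ∎

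## 4. Moves

For points $p,q$, let $B(p,q)$ be the value of $A(e,f)$ when $e$ is chosen just before $p$, and $f$ is then chosen before and sufficiently close to $q$. Put
$$K(p,q)=B(q,p)-B(p,q).$$
The matrix $K$ is skew-symmetric, and $K(p,q)=0$ unless $p\sim q$. For adjacent points it is a unit depending only on the directed chains, and it changes sign under mirroring.

Given any finite sequence of points $p_1,\dots,p_m$, we can use (G1) to choose distinct elements $e_s$ just before the $p_s$, successively closer, so that

$$A(e_s,e_t)=B(p_s,p_t)+[t<s]\,K(p_s,p_t). \tag{2}$$

Here $[t<s]$ is 1 if $t<s$ and 0 otherwise. In particular, finite row-by-column submatrices of $B$ and of $B+K$ are submatrices of $A$.

Fix a finite set $H$ of points and a vector $z\in R^H$. The *residual* of a state $\zeta\in R^H$ is the vector $\mathbf 1+Bz+K\zeta$. A *move at $p$* changes $\zeta_p$ arbitrarily. It is allowed when the residual at $p$ is zero.

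**Lemma 8.** (a) Every row-by-column minor of $K$ is zero or a unit.

(b) If $z\ne0$ sums to zero over the rows or over the columns, then no sequence of moves leads from $0$ to $z$.

*Proof.* (a) List a set $J$ of column points and then a set $I$ of row points, and repeat this list $t$ times. Over each of the two fields, the matrix given by (2) has rank $t\cdot\operatorname{rank}K[I,J]+O(1)$. By (R1), the two ranks of $K[I,J]$ agree.

(b) Apply (2) to the sequence of points moved, and give $e_s$ the increment of move $s$ as its coefficient. The conditions allowing the moves are exactly the equations in (R2). ∎

## 5. Lines run in parallel

**Lemma 9.** Let $\gamma=(v_n)$ be a line. Let $r,w$ be points off $\gamma$ of opposite kinds, where $w$ has a neighbour on $\gamma$. Let $y$ be the unique vector, supported on $r$ and the $v_n$ of its kind, such that $y_r=1$, $y$ vanishes far to the left, and $(Ky)_{v_n}=0$ for all $n$. Then $(Ky)_w=0$.

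*Proof.* By symmetry let $r$ be a row. The value $(Ky)_w$ is a quotient of minors, so by Lemma 8(a) it is zero or a unit. Suppose it is a unit.

Fix a subpath $Z$, with rows as its ends, containing all neighbours of $r$ and $w$ on $\gamma$. Let $H$ consist of $r$, $w$ and a much longer subpath, also with rows as its ends. We will contradict Lemma 8(b) with a vector $z$ supported on the columns of this subpath. By multiplying residuals by units and dividing coordinates by the same units, assume $K(v_n,v_{n+1})=1$.

*Tokens.* The *flow* of a row of the subpath is its residual. The *colour* of the first row is its coordinate in $\zeta$. The colour of each later row is that of the preceding row plus the residual of the column between them. Colours do not depend on $z$. A state is determined by its flows, its colours, $\zeta_r$ and $\zeta_w$.

A row with flow zero is *blank*. Any other row holds a *token* $(a)_\lambda$, where $a$ is its flow and $\lambda$ its colour. Moves on $\gamma$ recolour a blank row, or transfer flow between consecutive rows of equal colour. So tokens can slide through blanks. Given room, we can also apply the rules

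$$(a)_\lambda(b)_\lambda=(a+b)_\lambda,\qquad (0)_\lambda=1 \tag{3}$$

in both directions to the word of tokens. Comparing $\zeta$ with $\zeta-\zeta_ry$ shows that the residual at $w$ is

$$\text{constant}+\sum_nK(w,v_n)\operatorname{colour}(v_n)+(Ky)_w\,\zeta_r. \tag{4}$$

*Interchanging tokens.* Let $a_1,\dots,a_m$ be the nonzero values $K(v_n,w)$, in order. For $x,\lambda\in R$, put
$$g=(a_1x)_\lambda(a_2x)_0\cdots(a_mx)_0.$$
Suppose a word near $Z$ is surrounded by enough blanks. We can transfer an occurrence of $g$ to any other position in that word, as follows.

1. Slide the word to the left of $Z$, and make the residual at $r$ zero. If $r$ has a neighbour on $\gamma$, do this by equalizing the colours beside that neighbour and moving there. Otherwise $K(w,r)=(Ky)_w$ is a unit. In that case, recolour a neighbour of $w$ to make (4) vanish, and move at $w$.
2. Move at $r$ so that (4) will vanish when the neighbours of $w$ have colours $\lambda,0,\dots,0$. Slide all newly created tokens well to the right.
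3. Slide $g$ onto the neighbours of $w$ and erase it by a move at $w$. Bring the desired position of the word there, and create $g$ by the opposite move.
4. Slide the word back to the left, restore the colours of the blanks, and undo the moves of steps 2 and 1 that were made after the word was first slid left.

The undoing is legal because $\zeta_r$, $\zeta_w$ and every coordinate from the column preceding $Z$ onwards are as they were after step 2.

Consider the group defined by (3) and the relations making every $g$ central. Since $a_1$ is a unit, every token commutes with all tokens of colour 0. Those tokens are therefore central, and then so are all tokens. Only finitely many pairs of tokens exist, so their interchanges have derivations of bounded length.

Hence there is a subpath $Z'\supseteq Z$, independent of $H$ and $z$, with the following property. Whenever $Z'$ holds at most $|R|+1$ tokens, they can be permuted arbitrarily, with no net change to $\zeta_r$, $\zeta_w$, or the flows and colours outside $Z'$. Let $T$ be the number of rows of $Z'$.

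Suppose a state has at least $T$ blanks and more than $|R|$ tokens. Slide exactly $|R|+1$ tokens into $Z'$ and merge two of equal colour. Repeat this, and finally sort the remaining tokens. It follows that two states are connected by moves if both have $\zeta_r=\zeta_w=0$, both have at least $T$ blanks, and they have the same total flow in each colour.

*Choosing $z$.* Both $B$ and $B+K$ have unbounded rank on the rows and columns of $\gamma$. Otherwise one of them has only finitely many distinct rows and columns. It is then constant on the rows and columns of infinitely many widely separated edges, which we may take to have equal $K$-values. On these, the other matrix has one value on the diagonal and a different value elsewhere, contrary to Lemma 3.

The states $0$ and $z$ have the same colours. Equality of their total flows in each colour imposes $|R|$ homogeneous linear equations on $z$. Take $H$ so long that both ranks exceed $2(|R|+2T)$.

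Successively choose $T$ rows of $B$ and $T$ rows of $B+K$, each independent of the earlier rows and equations over both fields. This is possible because, by (R1), a largest set of rows independent over $F$ is also independent over $F'$, and each field excludes at most $|R|+2T$ of its members. We can therefore solve for $z$ so that the states $0$ and $z$ each have at least $T$ blanks. Then $z\neq0$, and the two states are connected. This contradicts Lemma 8(b). ∎

For a line $\gamma=(v_n)$, let the *layer* $L_n$ consist of the points that lie on some line and whose neighbours on $\gamma$ are exactly $v_{n-1}$ and $v_{n+1}$. Call $L_n$ *balanced* if $K[L_n,L_{n-1}\cup L_{n+1}]$ has rank one.

**Lemma 10.** (a) Every point in the component of $\gamma$ that lies on a line belongs to a layer.

(b) Points of $L_m$ and $L_n$ are adjacent exactly when $|m-n|=1$. Each $K[L_n,L_{n+1}]$ has rank one.

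(c) All row layers are balanced, or all column layers are balanced.

*Proof.* Applying Lemma 9 in both directions gives the following, for any line.

$(*)$ Suppose $r\sim w$ are off the line and $w$ has a neighbour on it. Then $r$ has a neighbour on the line to the left of some neighbour of $w$, and one to the right of some neighbour of $w$.

Indeed, otherwise $(Ky)_w=K(w,r)\neq0$. In particular, every point of the component is on $\gamma$ or adjacent to it.

Suppose $w\notin\gamma$ has extreme neighbours $v_a,v_b$ with $b\ge a+4$. Reroute $\gamma$ through $w$. Then $v_{a+1}$ and $v_{a+2}$ violate $(*)$ for the new line. So a point off a line in this component has either one neighbour on it, or two neighbours at distance two.

Suppose $w\notin\gamma$ has the single neighbour $v_n$ on $\gamma$ and lies on a line $\gamma'$. By $(*)$, both neighbours of $w$ on $\gamma'$ are adjacent to $v_{n-1}$. Thus $v_{n-1}$ is off $\gamma'$ and has exactly these two neighbours there. Since $v_{n-2}\not\sim w$, the point $v_{n-2}$ is also off $\gamma'$. Now $(*)$ for $\gamma'$, with the preceding paragraph, forces $v_{n-2}\sim w$. This contradiction proves (a).

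By $(*)$, only consecutive layers can be joined. For $w\in L_n$ and $r\in L_{n+1}$, both off $\gamma$, Lemma 9 reads
$$K(w,r)K(v_n,v_{n+1})=K(w,v_{n+1})K(v_n,r).$$
This proves (b).

If $L_m$ is unbalanced, choose $r\in L_m$ whose entries at $v_{m\pm1}$ are not proportional to those of $v_m$. By Lemma 8(a), the vector $y$ has unit entries at $v_{m+2},v_{m+4},\dots$. Let $n-m$ be positive and odd, and let $w\in L_n$. On $L_{n-1}$ we have $K(w,\cdot)=\rho K(v_n,\cdot)$ for some $\rho$. Since $(Ky)_w=(Ky)_{v_n}=0$, the same holds at $v_{n+1}$. So $L_n$ is balanced. Reversing $\gamma$ handles $n<m$. ∎

No component containing a line is its own mirror image. Otherwise mirroring would induce a kind-preserving automorphism, of order at most two, of the path of layers, and so would fix a layer. Some $p$ and $\bar p$ would then have a common neighbour, which is impossible.

## 6. A cancellation lemma

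This section depends only on $R$. Let $\Gamma$ be the complete bipartite graph on two copies of $R$, one for each kind. Let $\Sigma$ be its group of automorphisms preserving each part, and let $\mathbb T$ be its universal covering tree. Let $\Lambda$ be the group of all lifts to $\mathbb T$ of members of $\Sigma$, and let $\Lambda_0$ be the normal subgroup of deck transformations.

For $x\in\Sigma$ and a vertex $\lambda$ of $\Gamma$, define the *class* $C(x,\lambda)\subseteq\Lambda$. It consists of the lifts of $x$ that, for some lift $\tilde\lambda$ of $\lambda$, send a neighbour of $\tilde\lambda$ to a neighbour of $\tilde\lambda$. Call $\tilde\lambda$ a *witness*.

**Lemma 11.** There is an integer $N$ with the following property. For any classes $C_1,\dots,C_N$ and any $c_0,\dots,c_N\in V(\Gamma)\times\Sigma$, there are $i<j$ with $c_i=c_j$ and $1\in C_{i+1}\cdots C_j$.

*Proof.* Each class lies in one coset of $\Lambda_0$ and is invariant under conjugation by $\Lambda_0$. Conjugates of classes are classes. So $C'C=C\,C'^{\,C}$, where $C'^{\,C}$ is the conjugate of $C'$ by any member of $C$.

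Put $n=|\Sigma|$. Then $C^n\subseteq\Lambda_0$, so $C^n$ commutes with every class. Also $1\in C^n$. Indeed, fix $\tilde\lambda$. Each of its neighbours is sent to one of its neighbours by some member of $C$. Composing $n$ such steps gives a deck transformation that fixes a vertex, and hence is the identity.

By König's lemma it suffices to find $i,j$ in every infinite sequence. Discard an initial part so that each class that occurs does so infinitely often. Let $\mathcal C$ be the closure of these classes under conjugation by their members. Let $\mathcal T$ be the monoid of set products generated by $\mathcal C$. Let $\mathcal Z$ be its central submonoid generated by the sets $C^n$. Every member of $\mathcal Z$ contains 1.

In a long product some class occurs $n$ times, and these occurrences can be moved to the front. So every member of $\mathcal T$ has the form $ZT_0$, with $Z\in\mathcal Z$ and $T_0$ in a fixed finite set.

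Write $T\approx T'$ if $ZT=Z'T'$ for some $Z,Z'\in\mathcal Z$. The quotient is a finite monoid with invertible generators, hence a finite group. For each of the finitely many $T_0\approx1$, choose $Z\in\mathcal Z$ with $ZT_0\in\mathcal Z$. Let $Z_0$ be the product of these choices. Then $1\in Z_0T$ whenever $T\approx1$.

For each $C\in\mathcal C$, every sufficiently long stretch from a given position has its product in $C^n\mathcal T$. For a class that occurs, collect $n$ occurrences. The property passes from $C$ to $C^{C'}$ for any occurring $C'$: extend the stretch to include $C'$ and use $C^nC'=C'(C^{C'})^n$. Using successive stretches, we see that every sufficiently long stretch has its product in $Z_0\mathcal T$.

Choose $i<j$, far enough apart, with $c_i=c_j$ and equivalent initial products. Then $C_{i+1}\cdots C_j=Z_0T$ with $T\approx1$, so this product contains 1. ∎

Fix a vertex $o$ of $\mathbb T$. For each sequence of at most $N$ classes whose product contains 1, fix a factorization of 1 and witnesses for its factors. **Let $D$ exceed the distance from $o$ to every such witness by at least 10.**

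## 7. Boxes and links

By Lemma 7, compactness and Zorn's lemma, there is a minimal closed mirror-invariant set $Y$ of points containing a line. By minimality, every point of $Y$ lies on a line in $Y$. From now on, layers are intersected with $Y$. Distinct points of a layer have a common neighbour, so they lie in different chains.

Layers vary *continuously* in the following sense. As $p'\to p$ in $Y$, the layers within any fixed distance of $p'$ eventually lie, in order, in prescribed neighbourhoods of the corresponding layers around $p$. This follows from compactness, since limits of lines are lines and adjacency is closed.

Singleton layers are dense in $Y$. Otherwise take a nonempty open set $O$, within one chain, containing no singleton layer. Replace each vertex of a line that lies in $O\cup\bar O$ by another point of its layer. The resulting line avoids $O\cup\bar O$, contrary to minimality.

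There are also arbitrarily long runs of singleton layers. Given such a run, take a point of the next layer. By continuity, all nearby points are preceded by equally long runs, and one of these points forms a singleton layer.

We may therefore choose a small nonempty clopen interval $V_0$ of $Y$, in one directed chain, such that $V=V_0\cup\bar V_0$ satisfies:

* the layers within distance $D$ of a point of $V_0$ are singletons, whose directed chains do not depend on that point;
* distinct points of $V$ are at distance greater than $2D$ in $G[Y]$.

The two neighbours of a point of $V_0$ lie in two fixed chains. Call the corresponding ways of leaving it *up* and *down*. By minimality and compactness, every line in $Y$ meets $V$ at bounded intervals.

### Boxes

A *segment* is a sequence of layers from one point of $V$ to the next, identified with its mirror image. It has two distinct *ends* in $V_0\times\{\text{up},\text{down}\}$. Exchanging the ends defines a continuous involution $\iota$.

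Fix a segment with layers at *levels* $0,\dots,h$. Nearby segments have the same length, and we order them by their level-0 points. Call this order *time*.

**(T)** If $s'$ is earlier than $s''$, and $a'\in s'$ and $b''\in s''$ lie at consecutive levels, then $a'<b''$.

Suppose instead that $b''\le a'$. Start at level 0 of $s''$, follow $s''$ to $b''$, step to $a'$, and return along $s'$ to level 0. Then step to level 1 of $s''$, which is a strict inequality, and return to the start. This contradicts Lemma 6(b).

By (T), $\iota$ is locally monotone. So sufficiently small clopen intervals of ends have disjoint intervals as their images. Take a finite cover by such pairs of intervals and pass to successive differences. This partitions the segments into finitely many *boxes*.

The segments of a box lie near one *model* segment and satisfy (T). At either end they fill an interval of $V_0$. By Lemma 10(c), we can choose for each box a kind whose model layers are all balanced. Call the levels of that kind *plain*.

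Fix a line $\gamma=(v_n)$ in $Y$. Its visits to $V$ are *joints*, and the subpaths between consecutive joints are *blocks*. Distinct blocks lie in distinct segments. Write $\kappa(p,Q)$ for the common value of $K$ on adjacent points in the directed chain of $p$ and in the chain $Q$.

Let $z$ be finitely supported on the non-joint vertices of $\gamma$. For $m=n\pm1$, define
$$P^-_{nm}=\sum_{m'}\kappa(v_n,\text{chain of }v_{m'})\,z_{m'},\qquad P^+_{nm}=P^-_{nm}+K(v_n,v_m)z_m.$$
The sum is over the vertices at the level of $v_m$ in those blocks of the same box that are earlier, in the direction of $v_n$, than the block containing the edge $v_nv_m$.

**Lemma 12.** There is a finite partition of $Y$ into *cells* such that, whenever $z$ sums to zero on every cell,
$$(Bz)_n=P^-_{n,n-1}+P^-_{n,n+1}.$$

*Proof.* For $p\in Y$ and $q\in Y-V$, put $B^\circ(p,q)=\kappa(p,\text{chain of }q)$ if $p$ and $q$ lie at consecutive levels of one box and the segment of $q$ is earlier in the direction of $p$. Otherwise put $B^\circ(p,q)=0$.

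If $p$ is adjacent to neither $q$ nor $\bar q$, both $B$ and $B^\circ$ are constant near $(p,q)$. Near any other pair, (T) shows that $B-B^\circ$ is constant. By compactness, $B-B^\circ$ is constant on products of cells of some finite partition. Then $Bz=B^\circ z$. ∎

Refine the cells so that they determine the directed chain and, outside $V$, the box and the level.

### Links

A *window* is a finite run of consecutive blocks. Each block has two *sides*, $-$ and $+$, facing earlier and later times in the direction of its points. When two blocks of the window are consecutive in time within a box, their facing sides form a *link*.

A *labelling* assigns $\Xi^-_n,\Xi^+_n\in R$ to each vertex of the window. We require labels to vanish at joints, at their neighbours, and on unlinked sides.

Number the sides of a link 1 and 2. If a block is directed oppositely to the model, mirror it and negate its labels. This preserves all products $K(v_n,v_m)\Xi_m$. Let $s_j,t_j$ be the resulting labels at level $j$, and let $K^1,K^2$ be the weights along the two blocks.

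Let $a_1,a_2$ be the model points corresponding to the two blocks at level $j$. For $b$ at level $m=j\pm1$ of the model, put $\rho_{jm}=K(a_2,b)/K(a_1,b)$. By Lemma 10(b), this does not depend on $b$, and
$$K^2_{jm}=\rho_{jm}\rho_{mj}K^1_{jm}.$$
By Lemma 8(a), $\rho_{j,j-1}-\rho_{j,j+1}$ is zero or a unit. At a plain level it is zero, and we write $\rho_j$ for the common value. Put
$$\delta_{jm}=K^1_{jm}(\rho_{mj}t_m-s_m).$$
The labelling of the link is *admissible* if, for $0<j<h$,

$$\delta_{j,j-1}+\delta_{j,j+1}=0\ \ (j\text{ plain}),\qquad \delta_{j,j-1}=\delta_{j,j+1}=0\ \ (j\text{ not plain}). \tag{5}$$

The second condition says that $s_j=\rho_jt_j$ at the plain levels.

Recursively choose bijections $g_n$ from $R$ to the part of $\Gamma$ of the kind of $v_n$, such that
$$1+K(v_n,v_{n-1})a+K(v_n,v_{n+1})b=0\iff g_{n-1}(a)=g_{n+1}(b).$$
A labelling then gives two walks $\omega^\pm=(g_n(\Xi^\pm_n))_n$ in $\Gamma$ with the same ends. A *backtrack* is a subwalk $a,b,a$, and $b$ is its *tip*.

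**Lemma 13.** Suppose all links are admissibly labelled, $z=\Xi^+-\Xi^-$ sums to zero on every cell, and $\omega^-,\omega^+$ are homotopic with fixed ends. Then neither walk has a backtrack.

*Proof.* Because the cell sums vanish, reversing the direction changes the signs of both $\kappa$ and the partial sums of $z$. So $P$ on a given side does not depend on the direction used. It follows that $P=0$ on unlinked sides and $P^2_{jm}=\rho_{jm}P^1_{jm}$ across a link.

The error $E_{nm}=P^\pm_{nm}-K(v_n,v_m)\Xi^\pm_m$ is the same on both sides of a block. It vanishes on unlinked sides, and across a link it satisfies
$$E^2_{jm}=\rho_{jm}(E^1_{jm}-\delta_{jm}).$$
Induction along each box, using (5), gives $E_{n,n-1}+E_{n,n+1}=0$ away from the joints. At joints every term vanishes. By Lemma 12, $Bz=K\Xi^-$ at all interior vertices of the window.

If $z=0$, then $K\Xi^\pm=0$ at these vertices, so there is no backtrack.

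Suppose $z\neq0$. The residual of a state $\zeta$ at the interior vertices is $\mathbf 1+K(\Xi^-+\zeta)$. So changing the tip of a backtrack in the walk of $\Xi^-+\zeta$ is a legal move. Such changes slide backtracks along a walk, since $a,b,c,b$ can become $a,b,a,b$. Every walk can thus be turned into backtracks at its first vertex followed by its reduced walk. Hence homotopic walks of equal length are connected by moves, contradicting Lemma 8(b). ∎

## 8. Completion of the proof

A *bundle* is a maximal run of links whose first sides follow one another along the $-$ or $+$ boundary of the window, and whose second sides do likewise. Either boundary may be traversed in either direction.

*The numbers of bundles and of unlinked sides are bounded independently of the window.* Each box has at most two unlinked sides. For the bundles, consider the two joints at one end of a link as points of $V_0$, and say that its blocks leave them upwards. Suppose that the closed interval between these joints contains no end joint of the window, and that its downward ends lie in a single end of one box.

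No other joint lies in this interval, since its upward block would separate the linked blocks in time. So the two downward blocks are linked. By (T), their link uses the sides that continue the given link. Only boundedly many link ends fail our suppositions, because the intervals arising at each box end have disjoint interiors. This proves the bound.

Direct each bundle and number its sides consistently. The *type* of a link records its box and its direction of traversal. For each side it also records the sign, the direction along $\gamma$, and the cells and bijections $g_n$ of its vertices. There are finitely many types, so a bundle is a word over a finite alphabet.

Within distance $D$ of its joints, the two sides of a link have the same chains, so $K^1=K^2$ and $\rho=1$ there. The relation $s=t$ therefore says that the second walk is the image of the first under a single automorphism $\theta\in\Sigma$. This automorphism also agrees across the joints between consecutive links.

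The *boundary datum* at an end of a link is the pair consisting of $g_n(0)$ at the joint of side 2 and this $\theta$. A word of types is *consistent* if the data agree wherever consecutive letters meet. Bundles are consistent.

Call a nonempty consistent word *null* if its first and last data agree, and its letters have admissible labellings for which both side walks are closed and null-homotopic.

**Lemma 14.** Every consistent word of length $N$ has a null factor.

*Proof.* First consider one link, and call levels $D-1,\dots,h-D+1$ its *middle*. We use $s=t$ at levels at most $D$ and at levels at least $h-D$. We claim that there is a vertex $\lambda$ of $\Gamma$, depending only on the type, such that for every neighbour $\xi$ of $\lambda$ we can satisfy (5) with the following pattern in the middle.

* Side 2 is at $\lambda$ at every plain level.
* Side 1 is at $\xi$ at every non-plain level, except possibly at the tip of one backtrack.

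Put $s_j=\rho_jt_j$ at the plain levels. If $\rho_{m,m-1}=\rho_{m,m+1}$ for all $m$, take any $\lambda$ of the plain kind and make every $\delta$ zero.

Otherwise fix a level $m$ where these ratios differ. It is not plain, and $D<m<h-D$. Requiring a backtrack at $m$ on both sides gives two linear equations in $t_{m-1},t_{m+1}$. Their determinant is a unit multiple of $\rho_{m,m-1}-\rho_{m,m+1}$, so they have a solution. This determines $\lambda$.

Use the equations (5) at the plain levels to determine the remaining $t_j$ successively from both ends towards $m$. Only the equations at $m\pm1$ remain. They are two equations in $s_m,t_m$, again with unit determinant. This proves the claim.

Now let letter $i$ have the vertex $\lambda_i$ and the automorphisms $\theta_{i-1},\theta_i$ at its ends. Apply Lemma 11 to the classes $C(\theta_{i-1}\theta_i^{-1},\lambda_i)$ and the boundary data. Renumber the resulting factor $1,\dots,\ell$. Take the factorization $\tilde x_1\cdots\tilde x_\ell=1$ fixed in Section 6, with witnesses $\tilde\lambda_i$.

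Choose a lift $\tilde\theta_0$ of $\theta_0$ and put $\tilde\theta_i=\tilde x_i^{-1}\tilde\theta_{i-1}$. Then $\tilde\theta_\ell=\tilde\theta_0$. By the definition of a witness, there is a vertex $\tilde\xi_i$ for which both $\tilde\theta_{i-1}\tilde\xi_i$ and $\tilde\theta_i\tilde\xi_i$ are neighbours of $\tilde\lambda_i$. Label the middle of letter $i$ by the claim, taking $\xi$ to be the image of $\tilde\xi_i$ in $\Gamma$.

Lift side 2 of this middle at $\tilde\lambda_i$, and side 1 at $\tilde\xi_i$. By the pattern, the first and last edges of each lift contain its chosen vertex. So the first edges correspond under $\tilde\theta_{i-1}$, and the last edges correspond under $\tilde\theta_i$.

Lift the prescribed joint vertices of side 2 to within distance 2 of $o$, using the same lift for the first and the last. By the choice of $D$, we can connect them, through their prescribed neighbours, to the lifted middles by walks of the required lengths. Pad with backtracks where necessary.

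On side 1, use the preimages of these connecting walks under the appropriate $\tilde\theta_i$, so that $s=t$ there. The labellings are admissible. Both lifted walks are closed, since $\tilde\theta_\ell=\tilde\theta_0$. Thus the factor is null. ∎

*Proof of Theorem 1.* Let $S$ consist of the null words of length at most $N$ and the inconsistent words of length 2. By Lemma 14, every sufficiently long word has a factor in $S$. Fix a labelling witnessing each null word of $S$.

Take windows with strictly increasing numbers of blocks. Pass to a subsequence in which the bundles and unlinked sides have the same arrangement and directions along both boundaries, and corresponding unlinked sides carry the same zero-label walks.

By the Ehrenfeucht–Haussler–Rozenberg theorem, there is a further infinite subsequence in which each bundle arises from its predecessor by insertions from $S$. Only null words are inserted. Indeed, read the insertions backwards as deletions, and note that deleting a null factor preserves consistency.

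Each inserted word, with its fixed labelling, contributes a definite vector to the cell sums of $\Xi^+-\Xi^-$. These vectors lie in a finite group. By the pigeonhole principle, there are two windows in the subsequence between which the total contribution is zero.

In the larger window, give the inserted letters their fixed labellings and give everything else the label zero. All links are admissibly labelled, and all cell sums vanish.

Undoing the insertions removes null-homotopic closed subwalks from $\omega^-$ and $\omega^+$. It leaves the two zero-label walks of the smaller window, which are equal. So $\omega^-$ and $\omega^+$ are homotopic. At least one insertion occurred, so one of these walks contains a nonempty null-homotopic closed subwalk, and hence a backtrack. This contradicts Lemma 13 and proves the theorem. ∎
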